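\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{cite}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\def \R{\mathbb{R}}
\def \Rn{\mathbb{R}^n}
\def \Sn{S^{n-1}}
\def \e{\varepsilon}
\def \grad{\nabla}

\numberwithin{equation}{section}

\begin{document}

\title[Photoacoustic Imaging]{Photoacoustic Imaging with an Unknown Sound Speed}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the recovery of the sound speed of a medium, together with its optical properties, from photoacoustic measurements alone. We prove that every bounded measurable sound speed is uniquely determined, with no smallness, monotonicity or non-trapping condition. This holds when light obeys the diffusion equation in dimension $n\ge 3$, and when it obeys the radiative transport equation in dimension $n \ge 2$. In the second case the speed is given by an explicit formula with Lipschitz stability, and one fixed illumination suffices for uniqueness.
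\end{abstract}

\maketitle

\section{Introduction}
\subsection{Background}

Photoacoustic tomography (PAT) images the optical properties of tissue at the resolution of ultrasound. A pulse of light is absorbed, the resulting heating launches a pressure wave, and the wave is recorded outside the medium. The inversion is usually carried out in two stages. The initial pressure is first recovered from the recorded wave~\cite{SU09}. The optical coefficients are then recovered from the initial pressure, using either the diffusion equation~\cite{BU,BR} or the radiative transport equation (RTE)~\cite{BJJ}. This procedure requires the sound speed, which in tissue is heterogeneous and unknown.

Whether photoacoustic data also determine the sound speed is a long-standing question. For one measurement with an arbitrary initial pressure, the linearized problem is unstable in every scale of Sobolev spaces~\cite{SU13}. Uniqueness has been obtained under additional structure, such as radial symmetry~\cite{FH}, harmonicity or invariance conditions~\cite{LU,KM}, conditions of monotonicity type~\cite{KU}, or a constitutive constraint~\cite{Mor}. Since the illumination is at the disposal of the experimenter, it is natural to vary it. Kirsch and Scherzer~\cite{KS} did so for sectional illuminations, with the acoustic problem in the Born approximation. Ding, Ren and Vall\'elian~\cite{DRV} reconstructed the speed and the absorption numerically from several illuminations. To our knowledge, uniqueness for a general sound speed has remained open in both standard models of light propagation, even for smooth coefficients.

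Here we prove uniqueness in both models, for sound speeds that are merely bounded and measurable. The strategy comes from the work of Chung and Schotland on acousto-optic imaging~\cite{CS}. They convert boundary data into an internal functional that is bilinear in two solutions. They then evaluate it on sources of angular width $h$ and spatial period $h$, for which multiple scattering averages out, and obtain algebraic formulas for the coefficients. In PAT there is no acoustic modulation to supply such a functional. We obtain one from the autocorrelation of the radiated sound, which can be computed without knowing the speed. For the RTE we evaluate it on sources with the same scaling as in~\cite{CS}. For the diffusion equation we evaluate it on oscillating exponential solutions.

\subsection{Main Results}

Throughout, $X\subset\Rn$ is a bounded domain with smooth boundary and outward unit normal $\nu$, and $X^e=\Rn\setminus\overline X$ is connected. A \emph{sound speed} is a measurable function $c$ such that
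\[
0<c_-\le c\le c_+ \ \text{ in } \Rn, \qquad c=1 \ \text{ in } X^e,
\]
for some constants $c_\pm$. The pressure generated by $H\in L^2(X)$, extended by zero, is the solution of
\begin{equation}\label{Wave}
\partial_t^2p=c^2\Delta p \ \text{ in } \R\times\Rn,\qquad p|_{t=0}=H,\qquad \partial_tp|_{t=0}=0 .
\end{equation}
The \emph{measurement} is the restriction of $p$ to $(0,\infty)\times\Sigma$. Here $\Sigma$ is either $\partial X$ or an arbitrarily small nonempty open subset of $X^e$. Our first result extracts internal information from the measurement, with no knowledge of $c$.

\begin{prop}\label{InternalFunctional}
The measurement determines $p$ in $\R\times X^e$. Moreover:
\begin{enumerate}
\item[(a)] For every $\tau\in\R$ the autocorrelation
\begin{equation}\label{DefR}
R(\tau)=\lim_{T\to\infty}\frac2T\int_0^T\!\!\int_{X^e}p(t+\tau,x)\overline{p(t,x)}\,dx\,dt
\end{equation}
exists and is given by
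\begin{equation}\label{Functional}
R(\tau)=\int_Xp(\tau,x)\overline{H(x)}\,c^{-2}dx .
\end{equation}
In particular $R(0)=\int_X|H|^2c^{-2}dx$.
\item[(b)] The measurement determines $\int_XH\varphi\,c^{-2}dx$ for every harmonic function $\varphi$ on $\Rn$.
\end{enumerate}
\end{prop}

Part (b) is the low frequency identity of Liu and Uhlmann~\cite{LU}. Part (a) is a form of the classical fact that all of the energy is eventually radiated~\cite{LP}. For constant speed it is related to the trace identities of~\cite{FPR}. We prove both parts at the present level of regularity. Applying (a) to a difference of two sources shows that the measurement determines $H$ once $c$ is known.

In PAT the source $H=H_f$ depends linearly on an illumination $f$, and we write $R_f$ for the corresponding autocorrelation. By linearity we may use signed or complex illuminations, since these are combinations of nonnegative ones. When two media are compared, quantities belonging to the second carry a tilde.

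We begin with the diffusion model
\begin{equation}\label{Diffusion}
-\grad\cdot D\grad u_f+\sigma_au_f=0 \ \text{ in } X,\qquad u_f|_{\partial X}=f,\qquad H_f=\mu u_f .
\end{equation}
We assume that $D\in C^2(\overline X)$ is positive, that $\sigma_a\in L^\infty(X)$ is nonnegative, and that $\mu$ is measurable and lies between two positive constants on $X$. Physically $\mu=\Gamma\sigma_a$, where $\Gamma$ is the Gr\"uneisen coefficient. All of $c,D,\sigma_a,\mu$ are unknown, including their boundary values. Let $u_1$ be the solution with $f=1$, and put
\begin{equation}\label{Invariants}
B=\mu u_1,\qquad \gamma=Du_1^2 .
\end{equation}

\begin{theorem}\label{DiffusionRecovery}
Let $n\ge3$. Two media give the same measurement for every $f\in C^\infty(\partial X)$ if and only if
\[
c=\tilde c,\qquad B=\tilde B,\qquad \gamma=\kappa\tilde\gamma \ \text{ for some constant }\kappa>0 .
\]
In that case $H_f=\tilde H_f$ for all $f$. If in addition $\mu=\Gamma\sigma_a$ and $\tilde\mu=\Gamma\tilde\sigma_a$ with the same $\Gamma$, and $D=\tilde D$ at one point of $\partial X$, then $D=\tilde D$ and $\sigma_a=\tilde\sigma_a$.
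\end{theorem}

Two functions of the optical coefficients are all that can be recovered even when the speed is known~\cite{BR}. Theorem~\ref{DiffusionRecovery} therefore says that no information is lost by not knowing it.

We next consider the transport model
\begin{equation}\label{RTE}
\theta\cdot\grad u+\sigma(x)u=\int_{\Sn}k(x,\theta,\theta')u(x,\theta')\,d\theta',\qquad H_f=\mu\int_{\Sn}u\,d\theta ,
\end{equation}
for $n\ge2$, with $\mu$ as above. The coefficients $\sigma$ and $k$ are nonnegative, bounded and measurable, and vanish for $x\notin X$. We assume that $k$ is continuous in $\theta'$ and that $\int k\,d\theta'\le\sigma$. An illumination is a function $f$ on $\Rn\times\Sn$ that is constant along each line $t\mapsto(x+t\theta,\theta)$ and satisfies
\[
\|f\|_*=\int_{\Sn}\sup_x|f(x,\theta)|\,d\theta<\infty .
\]
We require that $u=f$ on each line before it meets $X$. For convex $X$ this is the usual incoming boundary condition. With $e_n$ the last coordinate vector, let
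\[
E(x,\theta)=\exp\left(-\int_0^\infty\sigma(x-t\theta)\,dt\right),\qquad E_\pm(x)=E(x,\pm e_n).
\]

\begin{theorem}\label{TransportRecovery}
For each $\psi\in C_c^\infty(X)$ there are bounded illuminations $f_h^\pm[\psi]$, independent of the medium, such that
\begin{equation}\label{Limit}
\lim_{h\to0}R_{f_h^\pm[\psi]}(h\tau)=\int_XI_\pm(x,\tau)|\psi(x)|^2dx,\qquad I_\pm(x,\tau)=\frac{\mu^2E_\pm^2}{c^2}\cos(\tau c).
\end{equation}
Hence the measurements determine $I_\pm$. With $\tau_0=1/c_+$, we have in $X$
\begin{equation}\label{Formulas}
c=\frac1{\tau_0}\arccos\frac{I_+(\cdot,\tau_0)}{I_+(\cdot,0)},\qquad
\sigma=\frac14\,\partial_{x_n}\log\frac{I_-(\cdot,0)}{I_+(\cdot,0)},\qquad
\mu=\frac{c\sqrt{I_+(\cdot,0)}}{E_+}.
\end{equation}
\end{theorem}

The source $f_h^\pm[\psi]$ is a grating that is in focus only on the support of $\psi$, and the pitch of the sound it emits reveals the local speed. These two effects are known in optics from structured illumination microscopy~\cite{NJW} and laser-induced gratings~\cite{NMLF}. The formulas \eqref{Formulas} lead to a two-sided stability estimate. Define
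\[
\|p\|_{\rm rad}^2=\limsup_{T\to\infty}\frac2T\int_0^T\!\!\int_{X^e}|p|^2dx\,dt .
\]

\begin{theorem}\label{Stability}
For two media with the same bounds $c_\pm$, let
\[
\delta=\sup\,\lim_{h\to0}\big|R_{f_h^\pm[\psi]}(h\tau)-\tilde R_{f_h^\pm[\psi]}(h\tau)\big|,
\]
where the supremum is over both signs, $\tau\in\{0,\tau_0\}$, and $\psi\in C_c^\infty(X)$ with $\|\psi\|_{L^2}=1$. Then
\[
C^{-1}\delta\le\|c-\tilde c\|_{L^\infty(X)}+\sum_\pm\|\mu E_\pm-\tilde\mu\tilde E_\pm\|_{L^\infty(X)}\le C\delta .
\]
Moreover $\delta\le C\sup\limsup_{h\to0}\|p-\tilde p\|_{\rm rad}$, where $p$ and $\tilde p$ are generated by the same illuminations $f_h^\pm[\psi]$. The constant $C$ depends only on $X$, $c_\pm$, upper bounds for $\sigma,\tilde\sigma$, and upper and lower bounds for $\mu,\tilde\mu$.
\end{theorem}

Finally, a slight regularity of $\mu$ reduces the number of illuminations to one. We say that $\mu$ is \emph{admissible} if its extension by zero lies in $H^\alpha(\Rn)$ for some $\alpha>0$. Bounded functions of bounded variation are admissible.

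\begin{theorem}\label{OneIllumination}
There is a nonnegative illumination $f_*$, depending only on $X$, with the following property. If two media in the transport model have admissible $\mu,\tilde\mu$ and give the same measurement for $f_*$, then
\[
c=\tilde c,\qquad\sigma=\tilde\sigma,\qquad\mu=\tilde\mu,\qquad H_{f_*}=\tilde H_{f_*} .
\]
\end{theorem}

\begin{remark}
All of these results use measurements for all positive times, and all use the fact that the initial pressure is produced by light. We make no claim about one measurement with an arbitrary initial pressure, so Theorem~\ref{Stability} does not conflict with~\cite{SU13}. That theorem involves the whole radiated field. Theorems~\ref{DiffusionRecovery} and~\ref{OneIllumination} are uniqueness statements only.
\end{remark}

Proposition~\ref{InternalFunctional} is proved in Section 2 and Theorem~\ref{DiffusionRecovery} in Section 3. Section 4 contains the proofs of Theorems~\ref{TransportRecovery} and~\ref{Stability}, and Section 5 that of Theorem~\ref{OneIllumination}.

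\section{Internal Functionals}

We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2(\Rn,c^{-2}dx)$. This norm is equivalent to the usual one. The operator $L=-c^2\Delta$ with domain $H^2(\Rn)$ is self-adjoint in this space, and $\langle L\phi,\phi\rangle=\int|\grad\phi|^2dx$. The solution of \eqref{Wave} is
\[
p(t)=\cos(t\sqrt L)H .
\]
The integral $\int_0^tp\,dt'$ is continuous in $t$ with values in $H^1(\Rn)$. This defines the trace of $p$ on $(0,\infty)\times\partial X$ as a distribution in $t$, and that trace determines the trace of the integral. For $s>0$ we set
\begin{equation}\label{DefV}
v_s=s\int_0^\infty e^{-st}p(t)\,dt=s^2(L+s^2)^{-1}H\in H^2(\Rn),
\end{equation}
so that
\begin{equation}\label{EqV}
-\Delta v_s=s^2c^{-2}(H-v_s).
\end{equation}

\begin{lemma}\label{NoEigenvalues}
The operator $L$ has no eigenvalues.
\end{lemma}

\begin{proof}
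Suppose that $L\phi=\omega^2\phi$. If $\omega=0$, then $\grad\phi=0$ and so $\phi=0$. If $\omega>0$, then
\[
\big(-\Delta+\omega^2(1-c^{-2})\big)\phi=\omega^2\phi .
\]
A Schr\"odinger operator with a bounded, compactly supported potential has no positive eigenvalues, by Rellich's theorem and unique continuation~\cite[Section XIII.13]{RS}. Thus $\phi=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{InternalFunctional}]
Suppose that two media give the same measurement. Then $v_s-\tilde v_s$ solves $(-\Delta+s^2)v=0$ in $X^e$ and vanishes on $\Sigma$. It follows that it vanishes in $X^e$, by an energy estimate if $\Sigma=\partial X$ and by analyticity if $\Sigma$ is open. The Laplace transform is injective and $p$ is even in $t$, so $p=\tilde p$ in $\R\times X^e$.

To prove (a), note that the domain of $\sqrt L$ is $H^1(\Rn)$, so that $1_X(\sqrt L+i)^{-1}$ is compact. By Lemma~\ref{NoEigenvalues} the spectrum of $\sqrt L$ is purely continuous. Under these two conditions the RAGE theorem~\cite[Theorem XI.115]{RS} states that
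\[
\lim_{T\to\infty}\frac1T\int_0^T\|1_Xe^{\pm it\sqrt L}H\|^2dt=0 .
\]
Since $\|p(t)\|\le\|H\|$, we may therefore replace the integral over $X^e$ in \eqref{DefR} by $\langle p(t+\tau),p(t)\rangle$. Let $m_H$ be the spectral measure of $H$ for $\sqrt L$. Then
\[
2\langle p(t+\tau),p(t)\rangle=\int_0^\infty\cos(\tau\omega)\,dm_H(\omega)+\int_0^\infty\cos((2t+\tau)\omega)\,dm_H(\omega).
\]
Since $m_H(\{0\})=0$, the time average of the last term tends to zero by dominated convergence. Hence
\begin{equation}\label{Spectral}
R(\tau)=\int_0^\infty\cos(\tau\omega)\,dm_H(\omega)=\langle\cos(\tau\sqrt L)H,H\rangle ,
\end{equation}
which is \eqref{Functional}.

To prove (b), multiply \eqref{EqV} by $\varphi$ and use Green's formula:
\[
\int_X(H-v_s)\varphi\,c^{-2}dx=s^{-2}\int_{\partial X}(v_s\partial_\nu\varphi-\varphi\,\partial_\nu v_s)\,dS .
\]
The right side is known, because $v_s\in H^2(\Rn)$ is known in $X^e$. As $s\to0$, the spectral theorem shows that $v_s$ converges in $L^2$ to the projection of $H$ onto $\ker L=\{0\}$. The left side thus tends to $\int_XH\varphi\,c^{-2}dx$.
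\end{proof}

\section{Recovering the Sound Speed in the Diffusion Model}

We now prove Theorem~\ref{DiffusionRecovery}. For smooth $f$, the solution $u_f$ of \eqref{Diffusion} belongs to $W^{2,r}(X)$ for every $r<\infty$~\cite[Theorem 9.15]{GT}. By the strong maximum principle $u_1>0$ on $\overline X$. Thus $\gamma\in C^1(\overline X)$ is positive, and $B$ lies between two positive constants. As in~\cite{BR}, the quotient $w_f=u_f/u_1$ satisfies
\begin{equation}\label{Conductivity}
\grad\cdot\gamma\grad w_f=0,\qquad w_f|_{\partial X}=f,\qquad H_f=Bw_f .
\end{equation}
This already proves that the conditions in the theorem are sufficient for the measurements to agree. For the rest of the section we assume that the measurements agree for all smooth $f$.

The plan is as follows. The behavior of the sound at short times determines $\gamma$, and hence the functions $w_f$. The two functionals of Proposition~\ref{InternalFunctional} then determine $c^{-2}B$ and $c^{-2}B^2$, from which $c$ can be solved for. The first step needs some care, because $c$ and $B$ need not have boundary values.

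\begin{lemma}\label{Oblique}
For each $x_0\in\partial X$ there are vectors $V,\tilde V\in\Rn$, with $V\cdot\nu(x_0)<0$, such that
\begin{equation}\label{ObliqueIdentity}
V\cdot\grad w_f(x_0)=\tilde V\cdot\grad\tilde w_f(x_0)\qquad\text{for all } f\in C^\infty(\partial X).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Phi_\lambda(x)=\lambda^{n-2}\Phi_1(\lambda x)$ be the positive, exponentially decaying fundamental solution of $-\Delta+\lambda^2$. For $\rho\in L^\infty(X)$ with $\rho\ge0$, let $v\in H^2(\Rn)$ solve $(-\Delta+s^2c^{-2})v=\rho$. The maximum principle gives $v\ge0$, and then
\[
\Phi_{s/c_-}*\rho\le v\le\Phi_{s/c_+}*\rho .
\]
In particular $v$ and $\Delta v$ are bounded, so $v$ is continuous. These inequalities show that the linear functional $\rho\mapsto v(x_0)$ is integration against a function $G_s$ on $X$ with
\[
\Phi_{s/c_-}(x-x_0)\le G_s(x)\le\Phi_{s/c_+}(x-x_0).
\]
By \eqref{EqV}, the function $v_s$ generated by $H_f=Bw_f$ satisfies
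\[
v_s(x_0)=\int_Xw_f\,d\pi_s,\qquad d\pi_s=s^2G_s\,c^{-2}B\,dx .
\]
The positive measure $\pi_s$ does not depend on $f$. The substitution $y=s(x-x_0)$ gives
\begin{equation}\label{Moments}
\int_X|x-x_0|^\beta d\pi_s\le C_\beta s^{-\beta},\qquad\beta\ge0 .
\end{equation}
Subtracting a constant from $f$ does not change $\grad w_f$ or $\grad\tilde w_f$, so we may assume that $f(x_0)=0$. Since $w_f\in C^{1,1/2}(\overline X)$, Taylor's formula and \eqref{Moments} yield
\begin{equation}\label{Taylor}
s\,v_s(x_0)=V_s\cdot\grad w_f(x_0)+O(s^{-1/2}),\qquad V_s=s\int_X(x-x_0)\,d\pi_s ,
\end{equation}
and the vectors $V_s$ are bounded.

We claim that $V_s\cdot\nu$ is negative and bounded away from zero for large $s$, where $\nu=\nu(x_0)$. Since $\partial X$ is smooth, $(x-x_0)\cdot\nu\le C|x-x_0|^2$ on $X$. By \eqref{Moments}, the set where $(x-x_0)\cdot\nu>0$ contributes $O(1/s)$ to $V_s\cdot\nu$. On the other hand, the ball with center $x_0-\nu/s$ and radius $1/(2s)$ lies in $X$ for large $s$. On this ball $s(x-x_0)\cdot\nu\le-1/2$, and the lower bound for $G_s$ shows that its $\pi_s$-measure is bounded below independently of $s$. The claim follows.

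The same construction for the second medium gives bounded vectors $\tilde V_s$. Choose a sequence $s\to\infty$ along which $V_s\to V$ and $\tilde V_s\to\tilde V$. The continuous functions $v_s$ and $\tilde v_s$ agree in $X^e$, and hence at $x_0$. Passing to the limit in \eqref{Taylor} gives \eqref{ObliqueIdentity}.
\end{proof}

The vectors $V$ and $\tilde V$ are unknown. We eliminate them by means of singular solutions, in the manner of Alessandrini~\cite{Ale}.

\begin{lemma}\label{SameGamma}
We have $\gamma=\kappa\tilde\gamma$ for a constant $\kappa>0$. Consequently $w_f=\tilde w_f$ for every $f$.
\end{lemma}

\begin{proof}
Fix $x_0\in\partial X$ and $z\in\Rn$ with $z\cdot\nu(x_0)>0$, and let
\[
\varphi_\lambda(x)=|\lambda(x-x_0)-z|^{2-n}.
\]
For large $\lambda$, the distance from the pole $x_0+z/\lambda$ to $\overline X$ is at least a constant times $1/\lambda$. Thus $\varphi_\lambda$ is harmonic near $\overline X$, and for fixed $r>n$ we have
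\[
\|\grad\varphi_\lambda\|_{L^r(X)}\le C\lambda^{1-n/r},\qquad\grad\varphi_\lambda(x_0)=(n-2)\lambda|z|^{-n}z .
\]
Take $f=\varphi_\lambda|_{\partial X}$. Then $w_f-\varphi_\lambda$ vanishes on $\partial X$ and
\[
\grad\cdot\gamma\grad(w_f-\varphi_\lambda)=-\grad\gamma\cdot\grad\varphi_\lambda .
\]
The $W^{2,r}$ estimate~\cite[Lemma 9.17]{GT} and Sobolev embedding give
\[
\|w_f-\varphi_\lambda\|_{C^1(\overline X)}\le C\lambda^{1-n/r}=o(\lambda),
\]
and the same holds for $\tilde w_f$. Divide \eqref{ObliqueIdentity} by $\lambda$ and let $\lambda\to\infty$. We find that $V\cdot z=\tilde V\cdot z$ for all $z$ in an open half space, so $V=\tilde V$.

Now let $f$ be arbitrary. The functions $w_f$ and $\tilde w_f$ have the same tangential derivatives on $\partial X$, and $V\cdot\nu\ne0$. Therefore \eqref{ObliqueIdentity} implies that $\partial_\nu w_f=\partial_\nu\tilde w_f$ at $x_0$, and so on all of $\partial X$. For the Dirichlet-to-Neumann maps $\Lambda_\gamma f=\gamma\,\partial_\nu w_f$, this reads
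\[
\Lambda_\gamma f=\kappa\Lambda_{\tilde\gamma}f,\qquad\kappa=(\gamma/\tilde\gamma)|_{\partial X}\in C^1(\partial X).
\]
Since $\int_{\partial X}\Lambda_\gamma f\,dS=0$, we have $\int_{\partial X}\kappa\Lambda_{\tilde\gamma}f\,dS=0$ for smooth $f$, and by density for $f\in H^{1/2}(\partial X)$. Taking $f=\kappa$ gives $\int_X\tilde\gamma|\grad\tilde w_\kappa|^2dx=0$. Hence $\kappa$ is constant and $\Lambda_\gamma=\Lambda_{\kappa\tilde\gamma}$. For $n\ge3$, a positive Lipschitz conductivity is determined by its Dirichlet-to-Neumann map~\cite{SyU,CR}. We conclude that $\gamma=\kappa\tilde\gamma$.
\end{proof}

To localize the internal functionals we use the following standard consequence of the construction of Sylvester and Uhlmann.

\begin{lemma}\label{Products}
Let $W\in L^\infty(X)$. Suppose that $\int_XWw_fw_g\,dx=0$ for all smooth $f$ and $g$, or that $\int_XWw_f\varphi\,dx=0$ for all smooth $f$ and all harmonic $\varphi$ on $\Rn$. Then $W=0$.
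\end{lemma}

\begin{proof}
By density, either identity extends to all $H^1(X)$ solutions $w$ of $\grad\cdot\gamma\grad w=0$. These are the functions $w=\gamma^{-1/2}v$ with
\[
(-\Delta+q)v=0,\qquad q=\frac{\Delta\sqrt\gamma}{\sqrt\gamma}=\frac{\Delta\sqrt D}{\sqrt D}+\frac{\sigma_a}{D}\in L^\infty(X).
\]
For $\zeta\in\mathbb C^n$ with $\zeta\cdot\zeta=0$ and $|\zeta|$ large, there is such a solution $v_\zeta=e^{\zeta\cdot x}(1+r_\zeta)$ with $\|r_\zeta\|_{L^2(X)}\le C/|\zeta|$~\cite{SyU}. Given $\xi\in\Rn$, choose orthonormal vectors $e,e'$ perpendicular to $\xi$, and let
\[
\zeta_\pm=\frac i2\xi\pm\left(\lambda e+i\sqrt{\lambda^2-|\xi|^2/4}\;e'\right).
\]
Then $\zeta_\pm\cdot\zeta_\pm=0$ and $\zeta_++\zeta_-=i\xi$. In the first case we use the pair $\gamma^{-1/2}v_{\zeta_\pm}$. In the second we use $\gamma^{-1/2}v_{\zeta_+}$ and $\varphi=e^{\zeta_-\cdot x}$. Letting $\lambda\to\infty$ shows that the Fourier transform of $1_XW\gamma^{-1}$, respectively $1_XW\gamma^{-1/2}$, vanishes at every $\xi$.
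\end{proof}

\begin{proof}[Proof of Theorem \ref{DiffusionRecovery}]
By Lemma~\ref{SameGamma}, $H_f=Bw_f$ and $\tilde H_f=\tilde Bw_f$ with the same $w_f$. Proposition~\ref{InternalFunctional}(b) gives
\[
\int_X\big(c^{-2}B-\tilde c^{-2}\tilde B\big)w_f\varphi\,dx=0
\]
for all harmonic $\varphi$. For real $f$ and $g$, the identity for $R(0)$ in Proposition~\ref{InternalFunctional}(a), applied to $f+g$ and $f-g$, gives
\[
\int_X\big(c^{-2}B^2-\tilde c^{-2}\tilde B^2\big)w_fw_g\,dx=0 .
\]
This extends to complex $f$ and $g$ by bilinearity. By Lemma~\ref{Products}, the positive functions $a=c^{-2}B$ and $b=c^{-2}B^2$ are the same for the two media. Since
\[
c=\frac{\sqrt b}{a},\qquad B=\frac ba ,
\]
we obtain $c=\tilde c$ and $B=\tilde B$, and hence $H_f=\tilde H_f$.

For the last assertion, note that $\gamma=D$ on $\partial X$, so that $\kappa=1$. From \eqref{Diffusion},
\[
-\grad\cdot\gamma\grad(1/u_1)=\grad\cdot D\grad u_1=\sigma_au_1=B/\Gamma,\qquad(1/u_1)|_{\partial X}=1 .
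\]
The function $1/\tilde u_1$ solves the same problem, so $u_1=\tilde u_1$. Finally $D=\gamma/u_1^2$ and $\sigma_a=B/(\Gamma u_1)$.
\end{proof}

\section{Recovering the Sound Speed in the Transport Model}

We turn to Theorems~\ref{TransportRecovery} and~\ref{Stability}. Let $K$ be the integral operator in \eqref{RTE}. For $S$ supported in $\overline X\times\Sn$, let
\[
\mathcal TS(x,\theta)=\int_0^\infty\exp\left(-\int_0^t\sigma(x-t'\theta)\,dt'\right)S(x-t\theta,\theta)\,dt .
\]
The RTE with illumination $f$ is the integral equation $u=Ef+\mathcal TKu$. Since $\int k\,d\theta'\le\sigma$, the norm of $\mathcal TK$ on $L^\infty$ is at most
\[
1-\exp(-\|\sigma\|_{L^\infty}\operatorname{diam}X)<1 .
\]
Also $\|K(Ef)\|_{L^\infty}\le\|k\|_{L^\infty}\|f\|_*$. The solution is therefore the sum of a ballistic and a scattered part,
\begin{equation}\label{Decomposition}
u=Ef+u^{\rm sc},\qquad u^{\rm sc}=\sum_{j=1}^\infty(\mathcal TK)^j(Ef).
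\end{equation}
In particular $\|u^{\rm sc}\|_{L^\infty}+\|H_f\|_{L^\infty}\le C\|f\|_*$.

We will use the averaging lemma of~\cite{GLPS}: if $w$ and $\theta\cdot\grad w$ lie in $L^2(\Rn\times\Sn)$, then $\int w\,d\theta\in H^{1/2}(\Rn)$, with the corresponding estimate. Fix $\chi\in C_c^\infty(\Rn)$ equal to one on $\overline X$.

\begin{lemma}\label{Scattered}
We have
\begin{equation}\label{Averages}
\left\|\chi\int u^{\rm sc}d\theta\right\|_{H^{1/2}}\le C\|f\|_*,\qquad\left\|\chi\int u\,d\theta\right\|_{H^{1/2}}\le C\|f\|_{L^\infty}.
\end{equation}
If $\|f_h\|_*$ is bounded and $K(Ef_h)\to0$ weak-$*$ in $L^\infty$, then the corresponding scattered parts satisfy $\int u_h^{\rm sc}d\theta\to0$ in $L^2(X)$.
\end{lemma}

\begin{proof}
The functions $u^{\rm sc}$ and $\theta\cdot\grad u^{\rm sc}=K(Ef)+Ku^{\rm sc}-\sigma u^{\rm sc}$ are bounded by $C\|f\|_*$. Similarly $u$ and $\theta\cdot\grad u$ are bounded by $C\|f\|_{L^\infty}$. The averaging lemma, applied to $\chi u^{\rm sc}$ and $\chi u$, gives \eqref{Averages}.

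For the last assertion, write $u_h^{\rm sc}=\mathcal TK(Ef_h)+\mathcal TKu_h^{\rm sc}$. By Fubini's theorem, $\mathcal T$ and $K$ are weak-$*$ continuous. Any weak-$*$ limit point $w$ of $u_h^{\rm sc}$ thus satisfies $w=\mathcal TKw$, and so vanishes. Hence $\int u_h^{\rm sc}d\theta\to0$ weakly in $L^2(X)$. The convergence is strong by \eqref{Averages} and Rellich's compactness theorem.
\end{proof}

We now define the sources. Write $x=(x',x_n)$, and parametrize the hemisphere $\theta_n>0$ by
\[
\theta(y)=\frac{(y,1)}{\sqrt{1+|y|^2}},\qquad y\in\R^{n-1},\qquad d\theta=(1+|y|^2)^{-n/2}dy .
\]
Given $\psi\in C_c^\infty(X)$, define for $\eta\in\R^{n-1}$
\[
A(x',\eta)=\frac{e^{-\pi(\eta_2^2+\dots+\eta_{n-1}^2)}}{2\pi}\int_\R\psi(x',t)e^{it\eta_1}dt ,
\]
where the Gaussian factor is absent if $n=2$. The function $A^*(\eta)=\sup_{x'}|A(x',\eta)|$ is rapidly decreasing, and by Fourier inversion
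\begin{equation}\label{Inversion}
\int_{\R^{n-1}}A(x',\eta)e^{-ix_n\eta_1}d\eta=\psi(x).
\end{equation}
Let $f_h^+[\psi]=0$ for $\theta_n\le0$, and
\begin{equation}\label{Sources}
f_h^+[\psi](x,\theta(y))=h^{1-n}(1+|y|^2)^{n/2}A(x'-x_ny,\,y/h)\,e^{i(x_1-x_ny_1)/h}.
\end{equation}
We also put $f_h^-[\psi](x,\theta)=f_h^+[\psi](x,-\theta)$. These functions are bounded. They depend on $x$ only through $x'-x_ny$, so they are constant along lines, and $\|f_h^\pm[\psi]\|_*=\int A^*d\eta$ does not depend on $h$.

\begin{lemma}\label{Focusing}
As $h\to0$,
\[
H_{f_h^\pm[\psi]}=\mu E_\pm\psi\,e^{ix_1/h}+o(1)\quad\text{in } L^2(X).
\]
\end{lemma}

\begin{proof}
We treat $f_h=f_h^+[\psi]$, the other sign being identical. First, the map $\theta\mapsto E(\cdot,\theta)$ is continuous into $L^2(X)$. This is clear when $\sigma$ is continuous and compactly supported. The general case follows by approximation, because the map $\sigma\mapsto\int_0^\infty\sigma(\cdot-t\theta)\,dt$, on functions supported in a fixed ball, is bounded from $L^2$ to $L^2(X)$ uniformly in $\theta$.

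The substitution $y=h\eta$ gives
\[
e^{-ix_1/h}\int_{\Sn}Ef_h\,d\theta=\int_{\R^{n-1}}E(x,\theta(h\eta))\,A(x'-hx_n\eta,\eta)\,e^{-ix_n\eta_1}d\eta .
\]
For fixed $\eta$, the integrand converges in $L^2(X)$ to $E_+(x)A(x',\eta)e^{-ix_n\eta_1}$, and its norm is at most $CA^*(\eta)$. By dominated convergence and \eqref{Inversion},
\[
\int_{\Sn}Ef_h\,d\theta=E_+\psi\,e^{ix_1/h}+o(1)\quad\text{in } L^2(X).
\]
Since $k$ is bounded and continuous in $\theta'$, the same argument gives
\[
K(Ef_h)=k(x,\theta,e_n)E_+\psi\,e^{ix_1/h}+o(1)\quad\text{in } L^2(X\times\Sn).
\]
The left side is bounded in $L^\infty$, and by the Riemann--Lebesgue lemma it tends to zero weak-$*$. Lemma~\ref{Scattered} now shows that the scattered part of \eqref{Decomposition} contributes $o(1)$ to $H_{f_h}$.
\end{proof}

The next lemma says that the part of the grating located at $x$ oscillates at frequency $c(x)/h$. No continuity of $c$ is required.

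\begin{lemma}\label{Frequency}
Let $F$ be bounded and continuous on $[0,\infty)$, and let $\phi\in L^2(\Rn)$. As $h\to0$,
\[
F(h\sqrt L)\big(\phi\,e^{\pm ix_1/h}\big)=F(c)\,\phi\,e^{\pm ix_1/h}+o(1)\quad\text{in } L^2(\Rn).
\]
\end{lemma}

\begin{proof}
Multiplication by $e^{\pm ix_1/h}$ is unitary, so
\[
L_h=e^{\mp ix_1/h}\,h^2L\,e^{\pm ix_1/h}=c^2(1\mp2ih\partial_{x_1}-h^2\Delta)
\]
is self-adjoint and nonnegative. For $\phi\in C_c^\infty(\Rn)$ we have $L_h\phi\to c^2\phi$, and therefore
\[
(L_h+1)^{-1}(c^2+1)\phi-\phi=(L_h+1)^{-1}(c^2-L_h)\phi\to0 .
\]
The functions $(c^2+1)\phi$ are dense in $L^2$. Thus $L_h$ converges to multiplication by $c^2$ in the strong resolvent sense. It follows that $F(\sqrt{L_h})\to F(c)$ strongly~\cite[Theorem VIII.20]{RS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TransportRecovery}]
Let $H=H_{f_h^\pm[\psi]}$. By \eqref{Spectral} and Lemmas~\ref{Focusing} and~\ref{Frequency},
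\[
R(h\tau)=\langle\cos(\tau h\sqrt L)H,H\rangle=\int_X\cos(\tau c)\,\mu^2E_\pm^2|\psi|^2c^{-2}dx+o(1),
\]
which is \eqref{Limit}. Letting $|\psi|^2$ run through an approximate identity recovers $I_\pm(\cdot,\tau)$ almost everywhere.

Since $I_+(\cdot,0)>0$ and $0<\tau_0c\le1$, the first formula in \eqref{Formulas} follows. For the second, observe that
\[
\log\frac{I_-(x,0)}{I_+(x,0)}=2\int_{-\infty}^{x_n}\sigma(x',t)\,dt-2\int_{x_n}^\infty\sigma(x',t)\,dt ,
\]
whose weak derivative in $x_n$ is $4\sigma$. As $\sigma$ vanishes outside $X$, we now know $E_+$, and the third formula gives $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Stability}]
For real $W\in L^\infty(X)$, the supremum of $|\int_XW|\psi|^2dx|$ over normalized $\psi\in C_c^\infty(X)$ is $\|W\|_{L^\infty}$. So by \eqref{Limit},
\[
\delta=\max_{\pm}\ \max_{\tau\in\{0,\tau_0\}}\|I_\pm(\cdot,\tau)-\tilde I_\pm(\cdot,\tau)\|_{L^\infty(X)} .
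\]
The functions $\mu E_\pm$ lie between two positive constants, and $\tau_0c\in[c_-/c_+,1]$. On these ranges, the map that takes $(c,\mu E_+,\mu E_-)$ to the four values $I_\pm(\cdot,0)$, $I_\pm(\cdot,\tau_0)$ is Lipschitz. Its inverse is given by the first formula in \eqref{Formulas} together with $\mu E_\pm=c\sqrt{I_\pm(\cdot,0)}$, and is also Lipschitz. This proves the two-sided estimate.

Next, the Cauchy--Schwarz inequality applied to \eqref{DefR} gives
\[
|R(\tau)-\tilde R(\tau)|\le\big(\|p\|_{\rm rad}+\|\tilde p\|_{\rm rad}\big)\|p-\tilde p\|_{\rm rad}.
\]
By Proposition~\ref{InternalFunctional} we have $\|p\|_{\rm rad}=\|H\|$. By Lemma~\ref{Focusing} this converges to $\|\mu E_\pm\psi\|\le C$ as $h\to0$. The same holds for $\tilde p$, and the last assertion follows.
\end{proof}

\section{Recovery from One Illumination}

To prove Theorem~\ref{OneIllumination}, we add together countably many of the sources \eqref{Sources} at widely separated frequencies. The idea of encoding many experiments in one source appears, for the wave equation, in the work of Helin, Lassas and Oksanen~\cite{HLO}.

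Let $\mathcal D$ be a countable set of real functions in $C_c^\infty(X)$ that is dense in the real space $L^2(X)$. Let $(\psi_j,\pm_j)$, $j\ge1$, be a sequence in which every element of $\mathcal D\times\{+,-\}$ occurs infinitely often. For numbers $h_j$ to be chosen below, put
\[
f_j=f_{h_j}^{\pm_j}[\psi_j],\qquad b_j(\theta)=\sup_x|f_j(x,\theta)|,\qquad g_j=b_j+\operatorname{Re}f_j .
\]
Each $g_j$ is a bounded nonnegative illumination, and $\|g_j\|_*\le2N_j$, where $N_j=\|f_j\|_*$ does not depend on $h_j$. Define $\e_1=1$ and $\e_j=\e_{j-1}/(j(N_j+1))$ for $j\ge2$. Then $\e_j\le\e_{j-1}/2$, and
\begin{equation}\label{Later}
\sum_{i>j}\e_iN_i\le\sum_{i>j}\frac{\e_{i-1}}i\le\frac{2\e_j}{j+1}.
\end{equation}
Next choose $0<h_j\le1/j$ recursively, so small that
\begin{equation}\label{Earlier}
h_j^{1/j}\sum_{i<j}\e_i\|g_i\|_{L^\infty}\le\frac{\e_j}j .
\end{equation}
The illumination of Theorem~\ref{OneIllumination} is
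\[
f_*=\sum_{j\ge1}\e_jg_j ,
\]
and the series converges in the norm $\|\cdot\|_*$.

\begin{lemma}\label{Separation}
Suppose that $\mu$ is admissible, and let $F\in C_c((0,\infty))$ be real. Fix $\psi\in\mathcal D$ and a sign. Then, as $j\to\infty$ through the indices with $(\psi_j,\pm_j)=(\psi,\pm)$,
\[
2\e_j^{-2}\|F(h_j\sqrt L)H_{f_*}\|^2\to\int_XF(c)^2\mu^2E_\pm^2\psi^2c^{-2}dx .
\]
\end{lemma}

\begin{proof}
Write $F_j=F(h_j\sqrt L)$ and $H_{f_*}=\sum_i\e_iH_{g_i}$. Since $\|H_{g_i}\|\le CN_i$, inequality \eqref{Later} shows that the terms with $i>j$ contribute $o(\e_j)$ to $F_jH_{f_*}$.

For the terms with $i<j$, choose $0<\alpha\le1/2$ with $\mu\in H^\alpha(\Rn)$. The space $H^\alpha\cap L^\infty$ is an algebra, so \eqref{Averages} gives $\|H_{g_i}\|_{H^\alpha}\le C\|g_i\|_{L^\infty}$. By interpolation between $L^2$ and $H^1$, we have $\|L^{\alpha/2}\phi\|\le C\|\phi\|_{H^\alpha}$. Since $|F(\omega)|\le C\omega^\alpha$, it follows that
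\[
\|F_jH_{g_i}\|\le Ch_j^\alpha\|g_i\|_{L^\infty}.
\]
For $j\ge1/\alpha$ we have $h_j^\alpha\le h_j^{1/j}$. By \eqref{Earlier}, these terms also contribute $o(\e_j)$.

It remains to consider $H_{g_j}=H_{b_j}+\operatorname{Re}H_{f_j}$. By \eqref{Sources}, the ballistic part of $H_{b_j}$ is
\[
\mu\int_{\R^{n-1}}E(x,\pm\theta(h_j\eta))A^*(\eta)\,d\eta ,
\]
which converges in $L^2(X)$ along our subsequence. The scattered parts form a precompact set in $L^2(X)$, by \eqref{Averages}. The operators $F_j$ are uniformly bounded and converge strongly to $F(0)=0$, so $F_jH_{b_j}\to0$. Finally, Lemmas~\ref{Focusing} and~\ref{Frequency} give
\[
F_j\operatorname{Re}H_{f_j}=F(c)\,\mu E_\pm\psi\cos(x_1/h_j)+o(1)\quad\text{in } L^2 .
\]
Since $\cos^2(x_1/h_j)\to1/2$ weak-$*$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{OneIllumination}]
By \eqref{Spectral}, the measurement determines the cosine transform of the spectral measure of $H_{f_*}$, and hence the measure itself. It therefore determines all of the norms $\|F(h_j\sqrt L)H_{f_*}\|$.

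Choose a compact interval in $(0,\infty)$ containing the ranges of $c$ and $\tilde c$. Apply Lemma~\ref{Separation} first with $F=1$ on this interval, and then with $F(\omega)=\omega$ on it. Since $\mathcal D$ is dense and all of the coefficients are bounded, we obtain
\[
c^{-2}\mu^2E_\pm^2=\tilde c^{-2}\tilde\mu^2\tilde E_\pm^2,\qquad\mu^2E_\pm^2=\tilde\mu^2\tilde E_\pm^2
\]
almost everywhere in $X$. Dividing gives $c=\tilde c$. The first identity says that $I_\pm(\cdot,0)=\tilde I_\pm(\cdot,0)$, so \eqref{Formulas} gives $\sigma=\tilde\sigma$ and $\mu=\tilde\mu$. Finally, $p-\tilde p$ now solves \eqref{Wave} with initial pressure $H_{f_*}-\tilde H_{f_*}$ and vanishes in $\R\times X^e$. By Proposition~\ref{InternalFunctional}(a), $H_{f_*}=\tilde H_{f_*}$.
\end{proof}

\end{document}
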